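\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\ts}{\otimes}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\ip}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rest}{Result}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{consq}[lem]{Consequence}
\newtheorem{assump}[lem]{Assumption}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

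\title[Volume-minimizing subgrassmannians]{Subgrassmannians and their dual cycles are volume-minimizing, provided they are not nearly square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the subgrassmannian $G_a(\R^{a+b})$ and its dual Schubert variety minimize volume in mod $2$ homology in every real Grassmannian containing them, provided $|a-b|\ge C_0\sqrt{\max\{a,b\}}$ for an absolute constant $C_0$. When $a$ and $b$ are even, they are also calibrated. This decides the subgrassmannian problem of Gluck, Morgan and Ziller outside a set of shapes of density zero. We also determine the comass and the calibrated submanifolds of every Pontryagin form $p_k$ with $k\ge2$. The case $k=1$ is due to Gluck, Mackenzie and Morgan. The main step is a sharp inequality for averaged projections, of the kind that Liu calls a moderation.
\end{abstract}
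\maketitle

\section{Introduction}
Cycles of least volume exist in all homology classes of a compact Riemannian manifold \cite{FF,Fl}, but they are seldom known explicitly, even on symmetric spaces. Complex Grassmannians are an exception, because of Wirtinger's inequality:
\begin{quote}
\emph{Every Schubert variety of a complex Grassmannian has least volume in its integral homology class.}
\end{quote}
This covers both the subgrassmannians and the cycles dual to Chern classes. We study the real versions of these two families.

Let $G=G_p(\R^{p+q})$ be the Grassmannian of unoriented $p$-planes, with the Hilbert--Schmidt metric on $\T_PG=\operatorname{Hom}(P,P^\perp)$. Let $\widetilde G$ be its double cover, the Grassmannian of oriented $p$-planes.

\begin{defn}\label{defcyc}
Let $1\le a\le p$ and $1\le b\le q$. Take subspaces $L_-\subset L_+$ and $L$ of $\R^{p+q}$, of dimensions $p-a$, $p+b$ and $q+a-b$ respectively. Set
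\begin{align*}
N_{a,b}&=\{P\in G\mid L_-\subset P\subset L_+\},\\
\Si_{a,b}&=\{P\in G\mid \dim (P\cap L)\ge a\}.
\end{align*}
We call $N_{a,b}\cong G_a(\R^{a+b})$ the subgrassmannian of shape $(a,b)$, and $\Si_{a,b}$ its dual cycle.
\end{defn}
The dimension of $N_{a,b}$ and the codimension of $\Si_{a,b}$ both equal $ab$. The dual cycles are the Thom--Porteous degeneracy loci of the tautological bundle, and they are singular in general. For instance, $\Si_{k,1}$ is the $k$-th Stiefel--Whitney cycle and $\Si_{2k,2}$ is the $k$-th Pontryagin cycle.

The following problem goes back to the work of Gluck, Morgan and Ziller \cite{GMZ}.
\begin{ques}\label{q1}
Which subgrassmannians minimize volume in their homology classes?
\end{ques}
The known positive results enlarge only one of the two dimensions:
\begin{quote}
\emph{If $b=q$, or symmetrically $a=p$, then $N_{a,b}$ is volume-minimizing.}
\end{quote}
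This was proved in $\widetilde G$ for even $q$ in \cite{GMZ}, using powers of the Euler form, and in $G$ by L\^e \cite{Le}, using integral geometry. The projective spaces $N_{a,1}$ are also minimizing, by the Pl\"ucker embedding and Crofton's formula.

When $2\le a<p$ and $2\le b<q$, the only shape we know to have been analyzed is $(2,2)$, and there the outcome is negative. Gluck, Mackenzie and Morgan \cite{GMM} computed the comass of the first Pontryagin form, see also \cite{Gu}:
\begin{quote}
\emph{For $p,q\ge4$, the comass of $p_1$ is $\frac32$ times its absolute value on the tangent planes of $N_{2,2}$.}
\end{quote}
Thus $p_1$ does not calibrate $N_{2,2}$. Their work leaves open the same problem in all higher degrees.
\begin{ques}\label{q2}
What is the comass of the Pontryagin form $p_k$ for $k\ge2$, and which submanifolds does it calibrate?
\end{ques}

It turns out that the behaviour of the shape $(2,2)$ is not typical.
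\begin{rest}
Outside a set of shapes of density zero, subgrassmannians and their dual cycles are volume-minimizing in every ambient Grassmannian.
\end{rest}
Here is the precise range. The number $C_0$ is an absolute constant, fixed in Section \ref{secwide}.
\begin{defn}\label{defadm}
A shape $(a,b)$ with $a\ge b$ is admissible if one of the following holds:
\begin{enumerate}
\item $b=1$ and $a\ge2$,
\item $b=2$ and $a\ge4$,
\item $a\ge4b$,
\item $a-b\ge C_0\sqrt a$.
\end{enumerate}
A shape $(a,b)$ with $a<b$ is admissible if $(b,a)$ is.
\end{defn}

\begin{thm}\label{thmmain}
Let $(a,b)$ be admissible, and let $p\ge a$ and $q\ge b$ be arbitrary.
\begin{itemize}
\item $N_{a,b}$ and $\Si_{a,b}$ represent non-zero mod $2$ homology classes of $G$. Each has least mass among all mod $2$ currents in its class.
\item If $a$ and $b$ are even, then their preimages in $\widetilde G$ are calibrated by invariant forms. Hence the preimages have least mass in their real and integral homology classes.
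\end{itemize}
\end{thm}
In particular, the theorem applies to all Stiefel--Whitney cycles and all Pontryagin cycles after the first ones.

Our answer to Question \ref{q2} is complete. Let $p_k$ be the $k$-th Pontryagin form of the tautological bundle with its standard connection. It vanishes unless $p\ge2k$ and $q\ge2$. Recall that for a $(p+2)$-dimensional subspace $Z$, the oriented Grassmannian $\widetilde G_p(Z)$ is a complex quadric.
\begin{thm}\label{thmpont}
For $k\ge2$, $p\ge2k$ and $q\ge2$, the comass of $p_k$ equals $(2k)!/(2\pi)^{2k}$. A connected oriented $4k$-dimensional submanifold of $\widetilde G$ is calibrated by
\[
(-1)^k\frac{(2\pi)^{2k}}{(2k)!}\,p_k
\]
if and only if it is a complex submanifold of some $\widetilde G_p(Z)$, with the complex orientation.
\end{thm}
Our answer to Question \ref{q1} is not complete. We do not decide the nearly square shapes, see Section \ref{secdis}.

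The method comes from Liu's proof that the cone over the Veronese $\mathbb{RP}^2$ is area-minimizing mod $2$ \cite{Liu}, which builds on work of Morgan \cite{Mo}. Liu averages the Jacobians of the projections onto the tangent planes of the candidate itself. He calls the candidate a \emph{moderation} if these projections have no cancellation and the average is largest on the candidate's own tangent planes. For a subgrassmannian, the latter condition is the following inequality. Write $V=\R^a\ts\R^b\subset\R^p\ts\R^q$ and $K=\Or(p)\times\Or(q)$. For an $ab$-dimensional subspace $W\subset\R^p\ts\R^q$, set
\[
I(W)=\int_K|\ip{W,gV}|\,dg .
\]
\begin{thm}\label{thmineq}
If $(a,b)$ is admissible, then $I(W)\le I(V)$ for all $W$. If $b=2$ and $a\ge4$, then equality forces $W\subset\R^p\ts F$ for a $2$-plane $F$, with $W$ invariant under the quarter turn of $F$.
\end{thm}
The case $b=q$ is the inequality underlying L\^e's theorem. The shape $(1,2)$ was treated by Cui, Jiao and Zhu \cite{CJZ}, who applied Liu's criterion to the determinantal cones left open by Kerckhove and Lawlor \cite{KL}. Averages like $I$ also appear in the probabilistic Schubert calculus of B\"urgisser and Lerario \cite{BL}.

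\subsection{Plan of our proof}
A Grassmannian has no linear projections. Their fibers are replaced by the translates of $\Si_{a,b}$. A generic translate meets $N_{a,b}$ exactly once, which is the analogue of having no cancellation. As in \cite{Le}, the kinematic formula then reduces Theorem \ref{thmmain} to a pointwise inequality, here Theorem \ref{thmineq}.

To prove Theorem \ref{thmineq}, we take $a\ge b$ and study a plane $W$ that maximizes $I$.
\begin{enumerate}
\item If $W$ uses only $b$ directions of $\R^q$, we are in L\^e's case.
\item We sum the second variations of $I$ along linear deformations of $\R^q$, in the manner of Lawson and Simons \cite{LS}. This shows that every direction used by $W$ has weight at least $a-b-1$. It also relates the weights on $\R^q$ to those on $\R^p$.
\item Suppose $W$ uses more than $b$ directions. For thin shapes, the lower bound on the weights alone gives $I(W)<I(V)$.
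\item For the other shapes, we project $W$ along a random direction of $\R^q$. The relation between the two sets of weights shows that some projected plane has a larger value of $I$.
\end{enumerate}

\subsection{Overview of the paper}
Section \ref{secbasic} fixes notation. Section \ref{secmod} deduces Theorem \ref{thmmain} from Theorem \ref{thmineq}. The four steps above occupy Sections \ref{secone} to \ref{secwide}. Theorem \ref{thmpont} is proved in Section \ref{secpont}, and Section \ref{secdis} describes what remains open.

\section{Basic definitions}\label{secbasic}
\subsection{Planes and matrices}
Throughout, $d=ab$. We identify $\R^p\ts\R^q$ with the space of $p\times q$ matrices. It is identified with each $\T_PG$, up to the action of $K$. A subspace and a unit simple multivector representing it are denoted by the same letter. Haar measures have total mass one, and $\|\cdot\|$ is the Hilbert--Schmidt norm.

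The comass of a form is its largest value on unit simple multivectors. A calibration is a closed form of comass one. A cycle on which it restricts to the volume form has least mass in its real homology class \cite{HL}.

\subsection{Three facts about cycles}
The first fact is standard Schubert geometry, see for instance \cite{BL}.
\begin{fact}\label{fctsch}
The tangent space of $N_{a,b}$ at $P$ is $(P\cap L_-^\perp)\ts(L_+\cap P^\perp)$. The compact algebraic set $\Si_{a,b}$ is the union of the smooth strata $\{\dim(P\cap L)=a+i\}$, $i\ge0$. These have codimension $(a+i)(b+i)$ when non-empty. The normal space of the top stratum at $P$ is $(P\cap L)\ts(P+L)^\perp$.
\end{fact}
So the tangent planes of $N_{a,b}$ and the normal planes of $\Si_{a,b}$ all lie in the orbit $KV$. The lower strata have codimension at least $3$ in $\Si_{a,b}$. Hence $\Si_{a,b}$ is a mod $2$ cycle of finite volume. Its preimage in $\widetilde G$ is an integral cycle once the top stratum is oriented.

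The next fact follows from polyhedral approximation \cite{Fl}, \cite[4.2.26, 4.4.6]{Fe}.
\begin{fact}\label{fctapp}
On a closed Riemannian manifold, the least mass of a mod $2$ current in a homology class equals the infimum of the volumes of smooth singular mod $2$ cycles in that class.
\end{fact}
\begin{fact}[Kinematic formula \cite{Ho}]\label{fctkin}
There is $c_G>0$ such that for all submanifolds $S,S'\subset G$ of complementary dimensions,
\[
\int_{\Or(p+q)}\#(S\cap \gamma S')\,d\gamma=c_G\int_S\int_{S'}\int_K|\ip{\T_xS,g\T^\perp_yS'}|\,dg\,dy\,dx .
\]
\end{fact}

\subsection{Gaussian matrices}
We use \cite{Mu} as a reference. A Gaussian matrix has independent standard normal entries. The $a$-th moment of the length of a Gaussian vector in $\R^j$ is
\[
M_j(a)=2^{a/2}\,\Gamma\big(\tfrac{j+a}2\big)\big/\Gamma\big(\tfrac j2\big).
\]
Set
\[
D_{b,a}=\prod_{j=1}^bM_j(a),\qquad R_j=\frac{M_{b+j}(a)}{M_j(a)}.
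\]
\begin{fact}\label{fctgauss}
Let $Y$ be a Gaussian $q\times b$ matrix with $q\ge b$.
\begin{itemize}
\item Its column space $F$ is uniformly distributed. Write $Y=UH$, where $U$ is an orthonormal frame depending only on $F$. Then the $b\times b$ matrix $H$ is independent of $F$, with density proportional to $|\det H|^{q-b}e^{-\|H\|^2/2}$.
\item $\E\, HH^T=q\,\mathrm{Id}$ and $\E (HH^T)^2=q(q+b+1)\,\mathrm{Id}$.
\item $\E|\det H|^a=\prod_{j=q-b+1}^qM_j(a)=D_{b,a}R_1\cdots R_{q-b}$.
\end{itemize}
\end{fact}
Let $\psi'(z)=(\log\Gamma)''(z)=\sum_{i\ge0}(z+i)^{-2}$. Then
\[
2\log R_j=\frac12\int_0^a\int_0^b\psi'\Big(\frac{j+x+y}2\Big)\,dy\,dx .
\]
Comparing the series with an integral gives $\psi'(z+\frac12)\le z^{-1}$ and $\psi'(z)\le z^{-1}+z^{-2}$. Therefore, for $j\ge1$,
\begin{align}
2\log R_j&\le(a+b)\log(a+b)-a\log a-b\log b,\label{eqR1}\\
2\log R_j&\le\int_0^a\int_0^b\Big(\frac1{j+x+y}+\frac2{(j+x+y)^2}\Big)dy\,dx.\label{eqR2}
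\end{align}

\section{Moderation in Grassmannians}\label{secmod}
In this section we assume Theorem \ref{thmineq} and prove Theorem \ref{thmmain}. Write $N=N_{a,b}$ and $\Si=\Si_{a,b}$.

\subsection{Mod $2$ homology}
For almost every $\gamma\in\Or(p+q)$, the space $\gamma L\cap L_+$ has dimension $a$ and meets $L_-$ trivially. Then $N\cap\gamma\Si$ is the single plane $L_-\oplus(\gamma L\cap L_+)$. By Sard's theorem the intersection is transverse for almost every $\gamma$. So the mod $2$ intersection number of $[N]$ and $[\Si]$ is $1$, and both classes are non-zero. Fact \ref{fctkin} gives
\begin{equation}\label{eqtight}
1=c_G\,I(V)\vol(N)\vol(\Si).
\end{equation}

Let $S$ be a smooth singular cycle homologous to $N$. For almost every $\gamma$, all simplices of $S$ and all their faces are transverse to all strata of $\gamma\Si$. Then $S$ meets $\gamma\Si$ only in the top stratum, at interior points where the simplices are immersed, and the number of these points is odd. Applying Fact \ref{fctkin} to the immersed parts of the simplices, and then Theorem \ref{thmineq}, we get
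\[
1\le c_G\vol(\Si)\int_SI(\T_xS)\,dx\le c_G\,I(V)\vol(S)\vol(\Si).
\]
By \eqref{eqtight}, $\vol(S)\ge\vol(N)$.

If instead $S$ is homologous to $\Si$, we intersect it with the translates of $N$ and obtain
\[
1\le c_G\vol(N)\int_SI(\T^\perp_xS)\,dx\le c_G\,I(V)\vol(N)\vol(S).
\]
Hence $\vol(S)\ge\vol(\Si)$. Fact \ref{fctapp} now gives the first bullet of Theorem \ref{thmmain}.

\subsection{Calibrations}
Let $a$ and $b$ be even. Then each plane $E\ts F$ in $KV$ has a canonical orientation, and $K$ preserves these orientations. The $d$-vector
\[
\Omega=\frac1{I(V)}\int_KgV\,dg
\]
is $K$-invariant. So it defines a parallel, hence closed, form on the symmetric space $\widetilde G$. Its comass is at most one by Theorem \ref{thmineq}.

For $g=(g_1,g_2)$, let $g_1'$ and $g_2'$ be the upper left $a\times a$ and $b\times b$ blocks. Then
\[
\ip{V,gV}=(\det g_1')^b(\det g_2')^a\ge0 ,
\]
so $\Omega=1$ on $KV$. By Fact \ref{fctsch}, $\Omega$ calibrates the preimage of $N$, and its Hodge dual calibrates the preimage of $\Si$. This proves the second bullet.\qed

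\section{Averaging over one factor}\label{secone}
\subsection{A Gaussian form of $I$}
Let $X=(x_1,\dots,x_a)$ and $Y=(y_1,\dots,y_b)$ be independent Gaussian matrices of sizes $p\times a$ and $q\times b$. For a $d$-vector $\xi$, set
\[
\omega(X,Y)=\bigwedge_{i=1}^a\bigwedge_{j=1}^bx_i\ts y_j,\qquad J(\xi)=\E|\ip{\xi,\omega(X,Y)}| .
\]
For square matrices $H_1,H_2$ we have
\begin{equation}\label{eqcov}
\omega(XH_1,YH_2)=(\det H_1)^b(\det H_2)^a\,\omega(X,Y).
\end{equation}
By Fact \ref{fctgauss}, $J$ is a constant multiple of $I$ on planes, and $J(V)=D_{a,b}D_{b,a}$. The advantage of $J$ is that it does not depend on the ambient dimensions. If $W\subset\R^p\ts F'$ with $\dim F'\ge b$, then $J(W)$ may be computed with $F'$ in place of $\R^q$.

\subsection{The case $q=b$}
The next lemma is L\^e's inequality \cite{Le} in Gaussian form. We include a proof.
\begin{lem}\label{lemle}
Let $W\subset\R^p\ts\R^b$ have dimension $ab$. Then
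\[
\E|\ip{W,\omega(X,\mathrm{Id})}|\le D_{a,b}.
\]
If $b=2$, equality forces $W$ to be invariant under the quarter turn of $\R^2$.
\end{lem}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto $W$. The integrand is the volume spanned by the vectors $\Pi(x_i\ts e_j)$. If $b=1$, these are independent Gaussian vectors of $W$, and equality holds.

Let $b\ge2$ and argue by induction on $a$. The volume is a product of two factors. The first is the volume spanned by the $b$ vectors $\Pi(x_a\ts e_j)$. When this is non-zero, let $W'$ be the orthogonal complement of these vectors in $W$. The second factor is the integrand for $W'$ and $x_1,\dots,x_{a-1}$. Since $W'$ depends only on $x_a$, the conditional mean of the second factor is at most $D_{a-1,b}$.

Define a symmetric matrix $A$ by $x^TAx=\frac1b\sum_j|\Pi(x\ts e_j)|^2$. By Hadamard's inequality and AM--GM, the first factor is at most $(x_a^TAx_a)^{b/2}$. We have $0\le A\le\mathrm{Id}$ and $\tr A=a$, so $A$ is a convex combination of projections of rank $a$. As $b\ge2$, convexity gives $\E(x_a^TAx_a)^{b/2}\le M_a(b)$. This closes the induction.

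If $b=2$ and equality holds, then $\Pi(x\ts e_1)$ and $\Pi(x\ts e_2)$ are orthogonal and of equal length for all $x$. So the $p\times p$ blocks of $\Pi$ satisfy $\Pi_{11}=\Pi_{22}$ and $\Pi_{21}=\Pi_{12}^T=-\Pi_{12}$. Thus $\Pi$ commutes with the quarter turn.
\end{proof}

\subsection{The weights of a plane}
\begin{defn}
Let $w_1,\dots,w_d$ be an orthonormal basis of $W\subset\R^p\ts\R^q$. For $y\in\R^q$, set
\begin{gather*}
\si=\sum_lw_l^Tw_l,\qquad\rho=\sum_lw_lw_l^T,\qquad\rho_y=\sum_l(w_ly)(w_ly)^T,\\
s(y)=\tr\rho_y=y^T\si y,\qquad t(y)=\tr(\rho\rho_y).
\end{gather*}
\end{defn}
Both $\si$ and $\rho$ have trace $d$. For an orthonormal basis $e_1,\dots,e_q$ of $\R^q$, the matrices $\rho_{e_j}$ are the diagonal $p\times p$ blocks of the projection $\Pi$ onto $W$, and their sum is $\rho$. In particular, for unit $y$,
\[
0\le\rho_y\le\mathrm{Id},\qquad 0\le t(y)\le d .
\]
We write $\si|_F$ for the restriction of the quadratic form $\si$ to a subspace $F$.
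\begin{lem}\label{lemwish}
Let $F$ be a uniformly distributed $b$-plane in $\R^q$. Then
\[
\frac{J(W)}{J(V)}\le\frac{\E\det(Y^T\si Y/a)^{a/2}}{D_{b,a}}=R_1\cdots R_{q-b}\;\E\det(\si|_F/a)^{a/2}.
\]
\end{lem}
\begin{proof}
Fix $Y$ and a $b\times b$ matrix $H$ with $\det H=1$. By \eqref{eqcov},
\[
\ip{W,\omega(X,Y)}=\ip{w_1YH\wedge\dots\wedge w_dYH,\ \omega(X,\mathrm{Id})}.
\]
By Lemma \ref{lemle}, Hadamard's inequality and AM--GM, the mean over $X$ of its absolute value is at most
\[
D_{a,b}\Big(\frac{\tr(H^TY^T\si YH)}{ab}\Big)^{ab/2}.
\]
The infimum over $H$ is $D_{a,b}\det(Y^T\si Y/a)^{a/2}$. Now average over $Y$ and use Fact \ref{fctgauss}.
\end{proof}

\section{The weights of a maximizer}\label{secmax}
From now on we write
\[
\de=a-b-1 .
\]
The following lemma holds for all shapes, including those with $a<b$.
\begin{lem}\label{lemsecond}
Suppose $W$ maximizes $J$ among $d$-planes. Then every unit vector $y\in\R^q$ satisfies
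\[
\max\{0,\,t(y)-s(y)\}\le|\si y|^2-\de\,s(y).
\]
\end{lem}
\begin{proof}
Let $\mu$ be the probability measure with density $|\ip{W,\omega(X,Y)}|/J(W)$ relative to the law of $(X,Y)$. Put $B=YY^T$. For a symmetric $q\times q$ matrix $A$ and small $\tau$, let $\xi_\tau$ be the image of the $d$-vector $W$ under $\mathrm{Id}\ts(\mathrm{Id}+\tau A)^{1/2}$. Moving this map onto $Y$ changes the covariance of the columns of $Y$, so
\[
\frac{J(\xi_\tau)}{J(W)}=\det(\mathrm{Id}+\tau A)^{-b/2}\;\E_\mu\exp\Big(\tfrac12\tr\big[(\mathrm{Id}-(\mathrm{Id}+\tau A)^{-1})B\big]\Big).
\]
Write $\widehat A=\Pi(\mathrm{Id}\ts A)\Pi$. Up to $O(\tau^3)$, we have
\begin{align*}
\log\frac{J(\xi_\tau)}{J(W)}&=\frac\tau2\big(\E_\mu\tr AB-b\tr A\big)\\
&\quad+\frac{\tau^2}8\big(\Var_\mu(\tr AB)+2b\tr A^2-4\E_\mu\tr A^2B\big),\\
\log|\xi_\tau|&=\frac\tau2\tr A\si-\frac{\tau^2}4\|\widehat A\|^2.
\end{align*}
Maximality says that $J(\xi_\tau)\le J(W)|\xi_\tau|$. The first order terms give $\E_\mu B=b\,\mathrm{Id}+\si$. The second order terms then give
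\begin{equation}\label{eqsecond}
\Var_\mu(\tr AB)+2\|\widehat A\|^2\le2b\tr A^2+4\tr A^2\si .
\end{equation}

Write $Y=UH$ as in Fact \ref{fctgauss}. By \eqref{eqcov}, under $\mu$ the matrix $H$ is still independent of $U$, and its law is that of Fact \ref{fctgauss} with $q+a$ in place of $q$. Since $B=UHH^TU^T$,
\[
\E_\mu B^2=(q+a+b+1)\,\E_\mu B .
\]

Choose an orthonormal basis with $e_1=y$, and put $A_l=\frac12(ye_l^T+e_ly^T)$ for $1\le l\le q$. Then $\tr A_lB=y^TBe_l$ and $4\sum_lA_l^2=(q+2)yy^T+\mathrm{Id}$. With $s=s(y)$, it follows that
\begin{align*}
\sum_l\Var_\mu(\tr A_lB)&=y^T\big(\E_\mu B^2-(\E_\mu B)^2\big)y\\
&=b(q+a+1)+(q+a+1-b)s-|\si y|^2,\\
\sum_l\big(2b\tr A_l^2+4\tr A_l^2\si\big)&=b(q+1)+(q+2)s+ab .
\end{align*}
Summing \eqref{eqsecond} over $l$ therefore gives
\[
2\sum_l\|\widehat A_l\|^2\le|\si y|^2-\de s .
\]
The left side is non-negative. In terms of the $p\times p$ blocks of $\Pi$, it equals
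\[
\sum_l\tr(\Pi_{11}\Pi_{ll})+\sum_l\tr(\Pi_{l1}^2)\ \ge\ t(y)-\sum_l\|\Pi_{l1}\|^2=t(y)-s ,
\]
where the last step uses $\Pi^2=\Pi$.
\end{proof}

\begin{consq}\label{consw}
Suppose $W$ maximizes $J$.
\begin{itemize}
\item Every non-zero eigenvalue of $\si$ is at least $\de$.
\item Given an orthonormal basis $e_1,\dots,e_q$, put $s_j=s(e_j)$, $t_j=t(e_j)$ and $\epsilon_j=\max\{0,\,s_j(s_j-\de)-t_j\}$. Then $\sum_j\epsilon_j\le4d$.
\end{itemize}
\end{consq}
\begin{proof}
For the first bullet, apply Lemma \ref{lemsecond} to an eigenvector.

For the second, consider the numbers $|\si e_j|^2-(\de-1)s_j-t_j$. They are non-negative by Lemma \ref{lemsecond}. Since $|\si e_j|^2\ge s_j^2$, they are at least $\epsilon_j$. Their sum is
\[
\tr\si^2-\tr\rho^2-(\de-1)d .
\]
Now apply Lemma \ref{lemsecond} with the two tensor factors exchanged, and sum over a basis of $\R^p$. This gives $\tr\si^2-d\le\tr\rho^2+(\de+2)d$. So the sum above is at most $4d$.
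\end{proof}

\section{Proof of Theorem \ref{thmineq} for thin shapes}\label{secthin}
By symmetry we may assume $a\ge b$. If $b=1$ and $a\ge2$, then $\si/a$ is a convex combination of projections of rank one. Convexity gives $\E(y^T\si y/a)^{a/2}\le M_1(a)$, and Lemma \ref{lemwish} finishes this case.

Let $b\ge2$, and let $W$ maximize $J$. We have $W\subset\R^p\ts\operatorname{im}\si$. Since $J(W)\ge J(V)>0$, Lemma \ref{lemwish} shows that $\si$ has rank at least $b$. We replace $\R^q$ by $\operatorname{im}\si$, and $W$ remains a maximizer. If now $q=b$, then Lemma \ref{lemle} and \eqref{eqcov} give both assertions of Theorem \ref{thmineq}. So it remains to rule out the following situation.
\begin{assump}\label{assumpm}
The plane $W$ maximizes $J$, the matrix $\si$ is invertible, and $m=q-b\ge1$.
\end{assump}
Under this assumption $\si\ge\de\,\mathrm{Id}$, by Consequence \ref{consw}. Thus $\tr(\si|_F)\le d-m\de$ for every $b$-plane $F$, and
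\begin{equation}\label{eqdet}
\det(\si|_F/a)^{1/b}\le1-\frac{m\de}d\le\Big(1-\frac\de d\Big)^m .
\end{equation}

\subsection{The shape $(4,2)$}
\begin{lem}\label{lem42}
Let $A\ge0$ be a $q\times q$ matrix of trace $2$, and let $Y$ be a Gaussian $q\times2$ matrix. Then
\[
\E\det(Y^TAY)^2\le24=D_{2,4},
\]
with equality only if $A$ has rank $2$.
\end{lem}
\begin{proof}
Call the left side $u$. We may take $A$ diagonal, with entries $z_i$ and power sums $\pi_l=\sum_iz_i^l$. By the Cauchy--Binet formula, $\det(Y^TAY)=\sum_{i<j}z_iz_j\Delta_{ij}^2$, where the $\Delta_{ij}$ are the $2\times2$ minors of $Y$. We have $\E\Delta_{12}^4=24$, $\E\Delta_{12}^2\Delta_{13}^2=8$ and $\E\Delta_{12}^2\Delta_{34}^2=4$. So the monomials of types $z_1^2z_2^2$, $z_1^2z_2z_3$ and $z_1z_2z_3z_4$ occur in $u$ with coefficients $24$, $16$ and $24$. Comparing coefficients,
\[
u=\pi_1^4+2\pi_1^2\pi_2+7\pi_2^2-8\pi_1\pi_3-2\pi_4 ,
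\]
which is the classical zonal polynomial $Z_{(2,2)}$.

Put $x=\pi_2$. Jensen's inequality with weights $z_i/2$ gives $\pi_3\ge x^2/2$ and $\pi_4\ge x^3/4$. Hence
\[
u\le16+8x-x^2-\tfrac12x^3 .
\]
The right side increases on $[0,\frac43]$ to $\frac{640}{27}<24$, and it decreases from $24$ on $[2,\infty)$.

For $\frac43\le x\le2$ we use the inequality $3\pi_3-5\pi_2+4\ge0$. To prove it, take a minimum point with the fewest non-zero entries. When the sum of two entries is fixed, the expression is affine in their product. If two non-zero entries differed, this affine function would have an interior minimum and so be constant, and we could make one of the entries zero. Hence there are $l$ non-zero entries, all equal to $2/l$, and the value is $4(l-2)(l-3)/l^2\ge0$. Consequently
\[
u\le\tfrac{112}3-\tfrac{56}3x+7x^2-\tfrac12x^3 .
\]
This function is convex on $[\frac43,2]$, with end values $\frac{640}{27}$ and $24$.

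Thus $u\le24$. Equality forces $x=2$ and $\pi_3=2$, so all non-zero entries equal $1$.
\end{proof}
For $(a,b)=(4,2)$, Lemmas \ref{lemwish} and \ref{lem42} give $J(W)<J(V)$ under Assumption \ref{assumpm}. This contradicts maximality.

\subsection{The shapes $(a,2)$ with $a\ge5$}
Here $R_j=(a+j)/j$. Lemma \ref{lem42}, applied to $A=\si/a$, reads
\[
\prod_{j=1}^m\frac{4+j}j\cdot\E\det(\si|_F/a)^2\le1 .
\]
We have $\frac{a+j}{4+j}\le\frac{a+1}5\le(\frac65)^{a-4}$ and $1-\frac\de d=\frac{a+3}{2a}\le\frac45$. By Lemma \ref{lemwish} and \eqref{eqdet},
\[
\frac{J(W)}{J(V)}\le\Big(\frac65\cdot\frac45\Big)^{m(a-4)}<1 ,
\]
which is again a contradiction.

\subsection{The shapes with $b\ge3$ and $a\ge4b$}
By Lemma \ref{lemwish} and \eqref{eqdet},
\[
\frac{J(W)}{J(V)}\le\prod_{j=1}^m\big(R_je^{-\de/2}\big).
\]
By \eqref{eqR1}, this is less than $1$ provided
\[
a-b-1-\big[(a+b)\log(a+b)-a\log a-b\log b\big]>0 .
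\]
The derivative of the left side in $a$ is $1-\log(1+b/a)>0$. At $a=4b$ the left side exceeds $b/3-1\ge0$, because $5\log5-4\log4<8/3$. This finishes cases (1)--(3) of Definition \ref{defadm}.

\section{Proof of Theorem \ref{thmineq} for the remaining shapes}\label{secwide}
We keep Assumption \ref{assumpm} and add the following.
\begin{assump}\label{assumpw}
We have $a<4b$ and $a-b\ge C_0\sqrt a$, where $C_0\ge20$.
\end{assump}
Then $b>100$ and $\de\ge(C_0-1)\sqrt a$. We will derive a contradiction for large $C_0$. In this section the constants $c>0$ and those in $O(\cdot)$ are absolute. In particular, they do not depend on $C_0$, $p$ or $q$.

\subsection{Notation}
Set
\[
n=m+a,\qquad Q=m+a+b,\qquad\lam_0=\frac{mQ}n .
\]
Then $\lam_0\ge m$, $\lam_0+d/n=q$ and $q+a=Q\le2n$. We will choose $h\in\{0,\de/2\}$ later, and we put $\lam=\lam_0-h$. For $r\ge0$, define
\[
\ka(r)=\frac1n-\frac{\log(1+r/n)}r=\int_0^1\Big(\frac1n-\frac1{n+\tau r}\Big)d\tau .
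\]
This function is increasing and concave, with $\ka(0)=0$ and $\ka'(0)=1/(2n^2)$. For $s\ge\de$ and $t\ge0$, define
\[
\Phi(s,t)=\log\Big(\lam+s+\frac tn\Big)-s\,\ka\Big(\frac ts\Big).
\]
This makes sense, because $\lam+s\ge m+\de/2$. Finally, put
\[
\Lambda_0=\log Q-a\ka(b).
\]
These choices are modelled on the plane $V$. It has $b$ directions with $(s,t)=(a,d)$ and $m$ directions with $(s,t)=(0,0)$. For $h=0$, these correspond to the values $\Lambda_0$ and $\log\lam_0$ of $\Phi$.

\subsection{Projecting along a random direction}
Take an orthonormal basis $e_1,\dots,e_q$ that diagonalizes the quadratic form $s(y)+t(y)/n$. Let $s_j,t_j,\epsilon_j$ be as in Consequence \ref{consw}. Thus
\[
s_j\ge\de,\qquad0\le t_j\le d,\qquad\sum_js_j=d,\qquad\sum_j\epsilon_j\le4d .
\]
\begin{lem}\label{lemproj}
We have
\[
\sum_j\Phi(s_j,t_j)\le m\log\lam_0+b\Lambda_0-h+2\log\Big(1+\frac d{mQ}\Big).
\]
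\end{lem}
\begin{proof}
Let $v$ be a uniformly distributed unit vector of $\R^q$. Let $\xi_v$ be the image of the $d$-vector $W$ under $\mathrm{Id}\ts(\mathrm{Id}-vv^T)$, so that $|\xi_v|^2=\det(\mathrm{Id}-\rho_v)$. A uniform $b$-plane in $v^\perp$ is a uniform $b$-plane in $\R^q$. Hence Fact \ref{fctgauss}, in dimensions $q$ and $q-1$, gives $J(W)=R_m\,\E J(\xi_v)$. Since $J(\xi_v)\le J(W)|\xi_v|$, we obtain
\begin{equation}\label{eqone}
1\le R_m\,\E\det(\mathrm{Id}-\rho_v)^{1/2}.
\end{equation}

The matrix $(\mathrm{Id}+\rho/n)(\mathrm{Id}-\rho_v)$ has non-negative eigenvalues. Applying $\log z\le z-1$ to them, we get
\[
\log\det(\mathrm{Id}-\rho_v)\le\tr\big(\rho\,\ka(\rho)\big)-s(v)-\frac{t(v)}n .
\]
By Jensen's inequality in an eigenbasis of $\rho$,
\[
\tr\big(\rho\,\ka(\rho)\big)=\sum_j\tr\big(\rho_{e_j}\ka(\rho)\big)\le\sum_js_j\,\ka(t_j/s_j).
\]
The quadratic form $z(v)=\lam|v|^2+s(v)+t(v)/n$ is positive definite, with eigenvalues $\lam+s_j+t_j/n$. We have $e^{-z/2}\le(q/e)^{q/2}z^{-q/2}$ for $z>0$. The formula for the volume of an ellipsoid gives
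\[
\E\, z(v)^{-q/2}=\prod_j(\lam+s_j+t_j/n)^{-1/2}.
\]
Together these estimates yield
\begin{equation}\label{eqT}
2\log\E\det(\mathrm{Id}-\rho_v)^{1/2}\le\lam-q+q\log q-\sum_j\Phi(s_j,t_j).
\end{equation}
Evaluating \eqref{eqR2} and using $nq=mQ+d$, we find
\begin{equation}\label{eqRm}
2\log R_m\le Q\log Q-q\log q-n\log n+m\log m+2\log\Big(1+\frac d{mQ}\Big).
\end{equation}
Finally, direct substitution shows that
\[
\lam_0-q+Q\log Q-n\log n+m\log m=m\log\lam_0+b\Lambda_0 .
\]
Now add \eqref{eqT} and \eqref{eqRm}, and use \eqref{eqone}.
\end{proof}

\subsection{Reduction to one variable}
Let $\alpha,\beta>0$ be determined by $\alpha-\beta=\de$ and $\alpha\beta=d$. Then $b<\beta<b+1$ and $a-1<\alpha<a$. Define
\begin{gather*}
\Theta(s)=\Phi\big(s,s(s-\de)\big)\ \text{ for }\de\le s\le\alpha,\qquad\Lambda=\Theta(\alpha)=\Phi(\alpha,d),\\
\bar s_j=\min\{s_j,\alpha\},\qquad\eta=\sum_j(s_j-\bar s_j).
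\end{gather*}
\begin{lem}\label{lemred}
We have $0\le\eta\le4b$ and $\Theta(\de)\le\Lambda\le\log Q$. Moreover,
\begin{equation}\label{equp}
\begin{split}
\sum_j\Theta(\bar s_j)-m\log\lam_0-b\Lambda\le{}&-h+\frac{b(h+1)}{Q-h-1}\\
&+\frac{8b}{m+\de}+2\log\Big(1+\frac d{mQ}\Big).
\end{split}
\end{equation}
\end{lem}
\begin{proof}
For $\de\le s\le\alpha$ and $0\le t\le d$, we have
\[
\partial_t\Phi=\frac1{n(\lam+s)+t}-\ka'(t/s).
\]
The denominator lies between $n(m+\de)/2$ and $nQ\le2n^2$. Hence
\begin{equation}\label{eqdt}
0\le\partial_t\Phi\le\frac2{n(m+\de)} .
\end{equation}
This gives $\Theta(\de)\le\Phi(\alpha,0)\le\Lambda$. The bound $\Lambda\le\log Q$ follows from $\lam+\alpha+d/n\le Q$.

We claim that for all $j$,
\begin{equation}\label{eqcol}
\Phi(s_j,t_j)\ge\Theta(\bar s_j)-\frac{2\epsilon_j}{n(m+\de)} .
\end{equation}
If $s_j\le\alpha$, this follows from \eqref{eqdt}. If $s_j>\alpha$, then
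\begin{equation}\label{eqeps}
\epsilon_j=(s_j-\alpha)(s_j+\beta)+(d-t_j).
\end{equation}
Since $\ka(t_j/s_j)\le\ka(t_j/\alpha)\le\beta/(2n^2)$, we have
\[
\Phi(s_j,t_j)\ge\Phi(\alpha,t_j)-\frac{(s_j-\alpha)\beta}{2n^2}.
\]
Now \eqref{eqdt}, \eqref{eqeps} and $n\ge m+\de$ give \eqref{eqcol} in this case too.

Equation \eqref{eqeps} and $\alpha+\beta\ge a$ also show that $\eta\le4d/a=4b$. Since $d/n\le b$, the errors in \eqref{eqcol} add up to at most $8b/(m+\de)$.

Finally, $s\,\ka(d/s)$ increases with $s$, because $\ka$ is concave and $\ka(0)=0$. Therefore $\Lambda\ge\log(Q-h-1)-a\ka(b)$, and so
\[
\Lambda_0-\Lambda\le\frac{h+1}{Q-h-1}.
\]
Inserting these estimates into Lemma \ref{lemproj} gives \eqref{equp}.
\end{proof}

\subsection{Concavity}
\begin{lem}\label{lemconc}
On $[\de,\alpha]$ we have
\[
\Theta''(s)\le-\frac s{12(n+\beta)^3}.
\]
If $h=0$, then $\Theta$ stays concave when it is extended to $[0,\de]$ as the affine function with values $\log\lam_0$ at $0$ and $\Theta(\de)$ at $\de$.
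\end{lem}
\begin{proof}
Put $r=s-\de$ and $f=n\lam+s(n+r)$. Then
\[
\Theta(s)=\log\frac fn-\frac sn+\log\Big(1+\frac rn\Big)+\de\int_0^1\frac{d\tau}{n+\tau r}.
\]
We have $f'=n+r+s$ and $f''=2$, so
\[
(\log f)''=\frac2f-\frac{(f')^2}{f^2}\le\frac1{(f')^2}.
\]
For the last term, substitute $w=\tau(n+r)/(n+\tau r)$. Then $d\tau/(n+\tau r)\le dw/n$, and hence
\[
\int_0^1\frac{2\tau^2\,d\tau}{(n+\tau r)^3}\le\frac2{3n(n+r)^2}.
\]
Let $y=s/(n+r)$. Since $\de\le n$, we have $\de/n\le y\le1$. Using $(1+y)^{-2}\le1-\frac34y$ on $[0,1]$, we conclude that
\[
(n+r)^2\,\Theta''\le\frac1{(1+y)^2}-1+\frac{2y}3\le-\frac y{12}.
\]
As $r\le\beta$, this proves the first assertion.

For the second, put $x=\lam_0+\de$. Then
\[
\Theta'(\de)=\frac1x+\frac\de{nx}-\frac\de{2n^2}\le\frac1x+\frac\de{2x^2}\le-\frac1\de\log\Big(1-\frac\de x\Big).
\]
The right side is the slope of the affine piece.
\end{proof}

\subsection{The case $m\le b/50$}
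Take $h=\de/2$. The slope of the chord of $\Theta$ over $[\de,\alpha]$ is $\ell=(\Lambda-\Theta(\de))/\beta$. We have $\Theta(\de)\ge\log\lam_0\ge\log m$, so Lemma \ref{lemred} gives $0\le\ell\le b^{-1}\log(Q/m)$. Also
\[
\sum_j(\alpha-\bar s_j)=q\alpha-d+\eta=(\beta+\de)(q-\beta)+\eta .
\]
By concavity,
\begin{align*}
\sum_j\Theta(\bar s_j)&\ge q\Lambda-\ell\sum_j(\alpha-\bar s_j)\\
&=\beta\Lambda+(q-\beta)\Theta(\de)-\ell\big(\de(q-\beta)+\eta\big)\\
&\ge b\Lambda+m\log\lam_0-\ell(\de m+4b).
\end{align*}
Since $Q\le m+5b$ and $x\log(1+5/x)$ is increasing, we have $\ell m\le\frac1{50}\log251<\frac18$. Also $4b\ell=O(\log a)$ and $Q-h-1\ge2b$. Comparing with \eqref{equp}, we obtain
\[
-\frac\de8\le-\frac\de2+\frac\de4+\frac{8b}\de+O(\log a).
\]
Therefore $\de=O(\sqrt a)$.

\subsection{The case $m>b/50$}
Take $h=0$. Now $q\le51m$ and $n+\beta\le5q$. Since $m>2$, we also have $q-\beta\ge m-1\ge q/102$.

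Extend $\Theta$ to $[0,\alpha]$ as in Lemma \ref{lemconc}. Its chord has slope $\ell=(\Lambda-\log\lam_0)/\alpha$, and
\[
0\le\ell\le\alpha^{-1}\log(n/m)=O(1/q).
\]
The difference between $\Theta$ and its chord is the integral of the Green's function of $[0,\alpha]$ against the non-negative measure $-\Theta''$. The Green's function at $(s,s')$ is at least $s(\alpha-s)s'(\alpha-s')/\alpha^3$. On $[\alpha-\beta/2,\alpha]$, an interval of length at least $\alpha/8$, Lemma \ref{lemconc} gives $-\Theta''\ge ca/q^3$. Hence
\[
\Theta(s)\ge\log\lam_0+\ell s+\frac{ca}{q^3}\,s(\alpha-s)\qquad\text{for }0\le s\le\alpha .
\]
We sum this over $s=\bar s_j$, using
\[
\ell d=\beta(\Lambda-\log\lam_0)\ge b(\Lambda-\log\lam_0),\qquad\sum_j\bar s_j(\alpha-\bar s_j)\ge\de\alpha(q-\beta).
\]
The result is
\[
\sum_j\Theta(\bar s_j)-m\log\lam_0-b\Lambda\ge\frac{c\,\de a^2}{q^2}-\ell\eta .
\]
Both $\ell\eta$ and the right side of \eqref{equp} are $O(b/q)$. So $\de a^2/q=O(b)$. But $q\de\le\tr\si=d\le a^2$, and therefore $\de^2=O(b)$.

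\subsection{Wrapping up the proof of Theorem \ref{thmineq}}
In both cases $\de\le C_1\sqrt a$ for an absolute constant $C_1$. Fix $C_0=\max\{20,C_1+2\}$. Then Assumptions \ref{assumpm} and \ref{assumpw} are incompatible. Together with Section \ref{secthin}, this rules out Assumption \ref{assumpm} for every admissible shape with $b\ge2$. Theorem \ref{thmineq} follows, and with it Theorem \ref{thmmain}.\qed

\section{Proof of Theorem \ref{thmpont}}\label{secpont}
In this section $(a,b)=(2k,2)$, so $J(V)=D_{a,2}D_{2,a}=(a!)^2$.

\subsection{The Pontryagin form as an average}
Let $\theta=(\theta_{ij})$ be the $p\times q$ matrix of coordinate $1$-forms on $\T_P\widetilde G$. Up to sign, the curvature of the tautological bundle is the skew matrix $\mathcal R_{ii'}=\sum_j\theta_{ij}\wedge\theta_{i'j}$. Thus
\[
(2\pi)^a\,p_k=\sum_{|\mathcal I|=a}\det\mathcal R_{\mathcal I}=\sum_{|\mathcal I|=a}(\Pf\mathcal R_{\mathcal I})^2,
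\]
where the sums run over principal submatrices.

Regard $x_i\ts y_j$ as the $1$-form $x_i^T\theta y_j$. By Wick's formula,
\[
\E_y\bigwedge_{i=1}^ax_i^T\theta y=\Pf(X^T\mathcal RX)=\sum_{|\mathcal I|=a}\det(X_{\mathcal I})\Pf\mathcal R_{\mathcal I}.
\]
The minors $\det X_{\mathcal I}$ are uncorrelated and have second moment $a!$. Grouping the factors of $\omega(X,Y)$ according to $y_1$ and $y_2$ introduces the sign $(-1)^k$. Therefore
\[
\varphi:=(-1)^k\frac{(2\pi)^a}{a!}\,p_k=\frac{\E\,\omega(X,Y)}{J(V)} .
\]

\subsection{The comass and the calibrated planes}
Theorem \ref{thmineq} gives $|\varphi(W)|\le J(W)/J(V)\le1$. It also shows that equality forces $W$ to be a complex subspace of $\R^p\ts F\cong\C^p$ for some $2$-plane $F$.

Conversely, let $W$ be such a subspace, with the complex orientation. This orientation does not depend on the orientation of $F$, as $a$ is even. Let $U$ be a complex $p\times a$ matrix whose columns form a unitary basis of $W$. Let $Y_F$ be the $2\times2$ matrix of $F$-components of $Y$. Then
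\[
\ip{W,\omega(X,Y)}=(\det Y_F)^a\,|{\det}_\C(X^TU)|^2 .
\]
By the Cauchy--Binet formula, its mean is $(a!)^2$. So $\varphi(W)=1$, and $\varphi$ has comass one. In particular, $\varphi$ calibrates all complex submanifolds of complex dimension $2k$ in the quadrics $\widetilde G_p(Z)$.

\subsection{The calibrated submanifolds}
Let $S$ be connected and calibrated by $\varphi$. At each $P\in S$, the tangent space is a complex subspace of $P\ts F_P$ for a $2$-plane $F_P\subset P^\perp$. The plane $F_P$ is the image of $\si$, so it depends smoothly on $P$. It remains to show that $Z=P\oplus F_P$ is constant.

Along $S$, take local orthonormal frames $e_1,\dots,e_p$ of $P$ and $f_1,f_2$ of $F_P$, and a local section $\nu$ of $Z^\perp$. Put $\theta_{ij}=\ip{de_i,f_j}$ and $\phi_j=\ip{f_j,d\nu}$. We have $\ip{de_i,\nu}=0$, and hence $\ip{e_i,d\nu}=0$. Taking the exterior derivative gives
\[
\theta_{i1}\wedge\phi_1+\theta_{i2}\wedge\phi_2=0\qquad\text{for all }i .
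\]
The complex linear forms $\theta_{i1}+\sqrt{-1}\,\theta_{i2}$ span the complex dual of $\T_PS$. So there are two indices $i,i'$ for which $\theta_{i1},\theta_{i2},\theta_{i'1},\theta_{i'2}$ are linearly independent at $P$. By Cartan's lemma, each $\phi_j$ lies in the span of the first two of these forms, and also in the span of the last two. Hence $\phi_1=\phi_2=0$.

Thus $d\nu$ takes values in $Z^\perp$, and $Z$ is constant. So $S$ is a complex submanifold of $\widetilde G_p(Z)$.\qed

\section{Discussions}\label{secdis}
\subsection{Comparison with the Veronese cone}
In \cite{Liu} the normal planes have dimension two, and the sharp bound for the average comes from the coherent state inequality of Lieb and Solovej. Our planes have arbitrary dimension $ab$, and the inequality has to hold for all $p$ and $q$ at once. Lemma \ref{lemsecond} is what makes this possible. It confines a maximizer to at most $ab/\de$ directions of $\R^q$, however large the ambient Grassmannian is.

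\subsection{Nearly square shapes}
Some restriction on the shape is necessary in Theorem \ref{thmineq}. For $(1,1)$, the line spanned by the $2\times2$ identity matrix has $J=1/\sqrt2$, while $J(V)=2/\pi$. For $(2,2)$, the inequality fails by \cite{GMM} and the formula for $\varphi$ in Section \ref{secpont}.

We do not know whether the inequality holds for the other non-admissible shapes when $a<p$ and $b<q$, nor whether the corresponding subgrassmannians minimize volume. The smallest such shapes are $(3,2)$ and $(3,3)$. The constant $C_0$ is effective, and we have not tried to optimize it. Exact squares need a further idea, since Lemma \ref{lemsecond} gives no lower bound on the weights when $a-b\le1$.

\end{document}
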